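\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\makeatletter
\let\c@equation\c@theorem
\makeatother

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Wb}{\overline{\mathcal{W}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

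\title{On the Poisson cocenter of symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conjecture of Etingof and Schedler on the Poisson cocenter of a symplectic resolution is false. There is a conical counterexample of dimension $8$, and the $D$-module form of the conjecture fails for a Nakajima variety of every wild quiver. We prove one half of the conjecture for all conical symplectic resolutions, and bound the error using the length of a torus fixed scheme. We obtain the whole conjecture for the slices in simply laced affine Grassmannians that are resolved by minuscule convolution.
\end{abstract}

\maketitle

\section{Introduction}

Symplectic resolutions give a common setting for Springer theory, quiver varieties and the geometric Satake correspondence. Their quantizations include central quotients of enveloping algebras and of finite $W$-algebras, spherical Cherednik algebras and truncated shifted Yangians. We refer to \cite{BPW,ES4} for background.

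The cocenter $\mathcal A/[\mathcal A,\mathcal A]$ of a quantization $\mathcal A$ bounds the number of its finite dimensional simple modules. In \cite{ES1}, Etingof and Schedler studied the classical limit of the cocenter, which bounds these numbers for all quantizations at once. They attached to an affine Poisson variety $X$ a $D$-module $M(X)$, recalled in Subsection \ref{basics}. The direct image of $M(X)$ to a point is the Poisson--de Rham homology $\HP^{DR}_*(X)$, and its degree zero part is the classical cocenter. We work over $\C$ and use the following terminology.

\begin{definition}
(i) Let $X$ be an affine Poisson variety, $A=\OO(X)$ and $\phi\in A$. The \emph{$\phi$-twisted Poisson cocenter} of $X$ is
$$\HP_0^\phi(X):=A\big/\operatorname{span}\bigl\{\{f,g\}+g\{f,\phi\}\bigm| f,g\in A\bigr\}.$$
For $\phi=0$ we get the \emph{Poisson cocenter} $\HP_0(X)=A/\{A,A\}$.

(ii) A \emph{symplectic resolution} is a projective birational morphism $\pi:\tX\to X$, where $X$ is normal and affine and $\tX$ is smooth with a symplectic form $\omega$. It is \emph{conical} if it is equivariant for an action of $\C^\times$ such that $A=\bigoplus_{k\geq0}A_k$, $A_0=\C$, and $\omega$ has weight $\ell>0$. We write $0\in X$ for the cone point and $2d=\dim X$.
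\end{definition}

\begin{conjecture}[Etingof--Schedler {\cite[\S1.3]{ES3}, \cite[\S6]{ES4}}]\label{conj}
Let $\pi:\tX\to X$ be a symplectic resolution, and $\Omega_{\tX}$ the canonical right $D$-module. Then

(a) $\HP_0(X)\cong H^{2d}(\tX,\C)$;

(b) $\HP^{DR}_i(X)\cong H^{2d-i}(\tX,\C)$ for all $i$;

(c) $M(X)\cong\pi_+\Omega_{\tX}$.
\end{conjecture}

Here (c) implies (b), and (b) implies (a). In the conical case, (a) says that the Poisson cocenter of $X$ has the same dimension as that of a smooth deformation of $X$. The conjecture is known for nilpotent cones and their Slodowy slices \cite{ES2}, for symmetric powers of symplectic surfaces and of Kleinian singularities \cite{ES3,ES4}, and for hypertoric varieties \cite{PS}. As far as we know, it has remained open in general, and in particular for quiver varieties and for slices in the affine Grassmannian.

Our first main result answers it in the negative.

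\begin{theorem}\label{false}
(i) Let $X$ be the intersection of the Slodowy slice to a minimal nilpotent element of $\mathfrak{sp}_6$ with the closure of the nilpotent orbit of Jordan type $(3,3)$. Then $X$ has dimension $8$ and admits a conical symplectic resolution $\tX$, with
$$\HP_0(X)\neq0\qquad\text{and}\qquad H^8(\tX,\C)=0 .$$
Thus all three parts of Conjecture \ref{conj} are false. There are conical counterexamples in every even dimension at least $8$.

(ii) Let $Q$ be a connected quiver without loops which is neither Dynkin nor extended Dynkin. Then some Nakajima variety $\mathfrak M(v,w)\to\mathfrak M_0(v,w)$ of $Q$ is a conical symplectic resolution for which Conjecture \ref{conj}\,(c) fails.
\end{theorem}

The obstruction is elementary. Every symplectic leaf contributes to $M(X)$, but a leaf contributes to $\pi_+\Omega_{\tX}$ only if the fibers over it are as large as semismallness allows. The question of when Spaltenstein varieties are Lagrangian has been studied before, see \cite{Li}, but we have not seen it connected with Conjecture \ref{conj}.

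Our second main result describes what survives.

\begin{theorem}\label{bound}
Let $\pi:\tX\to X$ be a conical symplectic resolution.

(i) There is a surjection of $D$-modules $\sigma:M(X)\twoheadrightarrow\pi_+\Omega_{\tX}$.

(ii) Let $\gamma$ be a second action of $\C^\times$ on $\tX$, which preserves $\omega$, commutes with the conical action and has finitely many fixed points. Let $X^\gamma$ be the fixed subscheme of $X$. Then
\begin{equation}\label{ineq}
0\leq\dim\HP_0(X)-\dim H^{2d}(\tX,\C)\leq\dim\OO(X^\gamma)-|\tX^\gamma| .
\end{equation}

(iii) If in (ii) we have $\dim\OO(X^\gamma)=|\tX^\gamma|$, and $\sigma$ is injective over $X\setminus\{0\}$, then $\sigma$ is an isomorphism.
\end{theorem}

The equality in (iii) is a numerical form of Hikita's conjecture \cite{Hi}. It is available for slices in the affine Grassmannian, and this leads to our third main result. The notation is explained in Section \ref{slices}.

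\begin{theorem}\label{true}
Let $G$ be a simple adjoint group of type $A$, $D$ or $E$. Let $\lambda=\lambda_1+\cdots+\lambda_k$ be a sum of minuscule coweights, and let $\mu\leq\lambda$ be dominant. Then all parts of Conjecture \ref{conj} hold for the convolution resolution of the slice $\Wb^\lambda_\mu$. In particular,
$$\dim\HP_0(\Wb^\lambda_\mu)=[V(\lambda_1)\otimes\cdots\otimes V(\lambda_k):V(\mu)],$$
a tensor product multiplicity for the Langlands dual group.
\end{theorem}

We take the general idea of bounding a cocenter by a spanning set and a generic count from the computation by Li and Shi \cite{LS} of the cocenter of the cyclotomic Sergeev algebra, which builds on \cite{GP,HS}. They rewrite elements modulo commutators and shorter terms until a small spanning set remains. They then compare its size with the cocenter of the generic, semisimple, algebra, and conclude by base change. They also treat the cocenter twisted by parity in the same way. The proof of Theorem \ref{bound} has some resemblance to theirs: the degree corresponds to the length, a smooth deformation to the generic algebra, and there is a twist, here by a moment map. The twist is what makes the rewriting work: the twisted relations have leading terms, and these generate the ideal of $X^\gamma$.

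Several other ideas are borrowed. Bounds by leading terms and the comparison with a smooth deformation appear in \cite{ES1,ES4}, and the lower bound in \eqref{ineq} is already known from that comparison. For the nilpotent cone, a rank count after Fourier transform goes back to Hotta and Kashiwara \cite{HK}. The relation between twisted traces of quantizations and fixed schemes is studied by Kamnitzer, McBreen and Proudfoot \cite{KMP}.

The paper is arranged as follows. Section 2 collects what we need on $M(X)$ and on symplectic resolutions. Section 3 contains the proof of Theorem \ref{false}. In Section 4 we prove the base change statement in Subsection 4.1 and find a spanning set of the twisted cocenter in Subsection 4.2; together they give Theorem \ref{bound}. In Section 5 we prove Theorem \ref{true} and say which cases we leave open.

\section{Preliminary}

\subsection{Some basics on the Poisson cocenter}\label{basics}
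All $D$-modules are algebraic right $D$-modules, and on affine varieties we identify them with their global sections.

Let $X$ be an affine Poisson variety and $A=\OO(X)$. Generators $x_1,\dots,x_n$ of $A$ give a closed embedding of $X$ in $V=\C^n$, with ideal $I$. Let $D$ be the algebra of polynomial differential operators on $V$. For $f\in A$, let $\xi_f$ be a vector field on $V$ which lifts the Hamiltonian vector field $\{f,-\}$. Following \cite{ES1}, put
\begin{equation}\label{defM}
M(X):=D\Big/\Bigl(ID+\sum_{f\in A}\xi_fD\Bigr).
\end{equation}

\begin{lemma}[\cite{ES1,ES4}]\label{ESfacts}
(i) Up to Kashiwara's equivalence, $M(X)$ does not depend on the embedding. It is compatible with restriction to affine open subsets, and $M(X\times Y)\cong M(X)\boxtimes M(Y)$. If $X$ is symplectic then $M(X)\cong\Omega_X$.

(ii) If $X$ has finitely many symplectic leaves, then $M(X)$ is holonomic and $\HP_0(X)$ is finite dimensional. The support of each composition factor of $M(X)$ is the closure of a leaf.
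\end{lemma}

For a holonomic module $F$ and an irreducible closed subset $Z$, let $m_Z(F)$ be the sum of the generic ranks along $Z$ of those composition factors of $F$ whose support is $Z$. This number is additive in $F$, and it can be computed on any open set that meets $Z$.

Let $\delta=D/\sum_ix_iD$ be the simple module supported at the origin. For a linear function $\phi$ on $V$, consider the right exact functor
$$\Phi_\phi(F):=F\otimes_D\C[V]e^\phi .$$
It is immediate from the definitions that
\begin{equation}\label{PhiM}
\Phi_\phi(M(X))=\HP_0^\phi(X),\qquad\Phi_\phi(\delta)=\C .
\end{equation}

\begin{lemma}\label{quotients}
Suppose that $X$ has finitely many symplectic leaves.

(i) We have $m_{\overline S}(M(X))\geq1$ for every leaf $S$.

(ii) Suppose that the $x_i$ are homogeneous of positive degree for a grading of $A$, and that the bracket is homogeneous. Then there is a surjection $M(X)\twoheadrightarrow\delta^{\oplus b}$ with $b=\dim\HP_0(X)$.
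\end{lemma}

\begin{proof}
(i) Since $\overline S$ is a Poisson subvariety of $X$, \eqref{defM} gives a surjection $M(X)\to M(\overline S)$. The restriction of $M(\overline S)$ to $S$ is $\Omega_S$.

(ii) Identify $\delta$ with the space of linear forms $\tau$ on $\C[V]$ that vanish in large degrees, with the action $(\tau\cdot P)(g)=\tau(Pg)$. The space $\HP_0(X)$ is graded and finite dimensional. So every linear form on it is an element of $\delta$, and this element is killed by $I$ and by all $\xi_f$. We get $b$ linearly independent homomorphisms $M(X)\to\delta$. As $\delta$ is simple and $\operatorname{End}_D(\delta)=\C$, they combine to a surjection onto $\delta^{\oplus b}$.
\end{proof}

\subsection{Conical symplectic resolutions}
Let $\pi:\tX\to X$ be a conical symplectic resolution. We take the $x_i$ homogeneous of positive degree, regard $\pi$ as a map to $V$, and put
$$P:=\pi_+\Omega_{\tX}.$$
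The bracket of $A$ has degree $-\ell$. We use the following known facts.

\begin{lemma}\label{resfacts}
(i) \cite{Ka1} The variety $X$ has finitely many symplectic leaves, and $\pi$ is semismall.

(ii) \cite{BM} The complex $P$ is a semisimple holonomic module in degree $0$. If $Z\subset X$ is irreducible and closed and $x\in Z$ is general, then
$$m_Z(P)=\dim H^{\codim Z}(\pi^{-1}(x),\C).$$

(iii) \cite[\S2]{BPW} Restriction gives $H^*(\tX,\C)\cong H^*(\pi^{-1}(0),\C)$.

(iv) \cite{Ka2,Na}, \cite[\S2]{BPW} There are $\C^\times$-equivariant maps $\widetilde{\cX}\xrightarrow{\Pi}\cX\xrightarrow{t}\C$, with $t$ of weight $\ell$, whose fiber at $t=0$ is $\pi$ and which have the following properties. The map $\widetilde{\cX}\to\C$ is smooth, and $\omega$ extends to a relative symplectic form of weight $\ell$. The variety $\cX$ is affine, flat over $\C$, and $\OO(\cX)=\OO(\widetilde{\cX})$ is non-negatively graded. The map $\Pi$ is projective, and is an isomorphism over $t\neq0$.
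\end{lemma}

By (ii) and (iii) we can write
\begin{equation}\label{split}
P=P'\oplus\delta^{\oplus a},\qquad a=\dim H^{2d}(\tX,\C),
\end{equation}
where $\delta$ is not a composition factor of $P'$.

Call a leaf $S$ \emph{relevant} if $2\dim\pi^{-1}(x)=\codim S$ for general $x\in S$. Lemma \ref{quotients}\,(i) and Lemma \ref{resfacts}\,(ii) give the following.

\begin{corollary}\label{relevant}
If Conjecture \ref{conj}\,(c) holds for $\pi$, then every symplectic leaf of $X$ is relevant.
\end{corollary}

\section{Counterexamples to Conjecture \ref{conj}}

{\bf Proof of Theorem \ref{false}\,(i)}:
Let $E=\C^6$ with a symplectic form $\langle-,-\rangle$, and $\mathfrak g=\mathfrak{sp}(E)$. Let $Y$ be the variety of isotropic planes $U\subset E$. It has dimension $7$, and
$$T^*Y=\bigl\{(U,x)\in Y\times\mathfrak g\bigm| xE\subset U^\perp,\ xU^\perp\subset U,\ xU=0\bigr\}.$$

{\it Step 1.} We construct the resolution. For $(U,x)\in T^*Y$, the element $x$ induces maps $E/U^\perp\to U^\perp/U\to U$ between planes. The first is arbitrary, and the second is its adjoint up to sign. For general $x$ both are bijective, so that $x$ has Jordan type $(3,3)$ and $U=x^2E$. Hence $(U,x)\mapsto x$ is a projective birational map from $T^*Y$ onto the closure $\overline{\mathbb O}$ of the orbit of type $(3,3)$.

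By Kraft and Procesi \cite{KP}, a nilpotent orbit closure in a symplectic Lie algebra is normal unless it has a minimal degeneration of their type (e). The only minimal degeneration of $(3,3)$ is $(2,2,2)$, which is of their type (d), with singularity $A_1$. So $\overline{\mathbb O}$ is normal.

Fix $0\neq v\in E$ and let $e=\langle v,-\rangle v$. This is a minimal nilpotent element, and its orbit has dimension $6$. Let $\mathcal S$ be the Slodowy slice at $e$, let $X=\mathcal S\cap\overline{\mathbb O}$, and let $\tX\subset T^*Y$ be the preimage of $X$. The action map $Sp(E)\times\mathcal S\to\mathfrak g$ is smooth. Therefore $X$ is normal of dimension $14-6=8$, the variety $\tX$ is smooth, and $\pi:\tX\to X$ is projective and birational. The form of $T^*Y$ restricts to a symplectic form on $\tX$. The Kazhdan action makes $\pi$ conical, with cone point $e$ and $\ell=2$; see \cite{GG,Gi}.

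\smallskip
{\it Step 2.} We show that $\HP_0(X)\neq0$. The coordinates on $\mathcal S$ have Kazhdan degree at least $2$, so $A_1=0$. The bracket has degree $-2$ and kills constants. Hence $\{A,A\}\subset\bigoplus_{k\geq2}A_k$, and the class of $1$ in $\HP_0(X)$ is nonzero.

\smallskip
{\it Step 3.} We show that $H^8(\tX,\C)=0$. Suppose that $(U,e)\in T^*Y$. If $eU^\perp=0$, then $U^\perp\subset v^\perp$, and so $v\in U$. Otherwise $\C v=eU^\perp\subset U$. Conversely, if $v\in U$ then $(U,e)\in T^*Y$. Thus
$$\pi^{-1}(e)=\{U\in Y\mid v\in U\}=\PP(v^\perp/\C v)\cong\PP^3 ,$$
and Lemma \ref{resfacts}\,(iii) gives $H^8(\tX,\C)=0$.

\smallskip
So (a) fails for $X$, and hence so do (b) and (c). Finally, $X\times(\C^2/\{\pm1\})^j$ is resolved by $\tX\times(T^*\PP^1)^j$. Step 2 applies to it without change, and its central fiber $\PP^3\times(\PP^1)^j$ has no cohomology in degree $8+2j$.
\qed

\medskip
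For part (ii), let $(-,-)$ be the symmetric Cartan form of a quiver, $\epsilon_i$ the coordinate vectors, and $p(\alpha)=1-\frac12(\alpha,\alpha)$. The next lemma is a special case of results of Crawley-Boevey and of Bellamy and Schedler.

\begin{lemma}\label{CB}
Let $\alpha$ be a dimension vector with positive entries for a connected quiver which is not extended Dynkin. Assume that $(\alpha,\epsilon_i)\leq0$ for all $i$, and that no arrow whose removal disconnects the quiver has an end $i$ with $\alpha_i=1$.

(i) \cite[Theorems 1.2 and 8.1]{CB1} The scheme of representations of dimension $\alpha$ of the preprojective algebra is reduced and irreducible, and its general point is simple.

(ii) \cite{CB2,BS} Its affine quotient is normal of dimension $2p(\alpha)$, and the symplectic leaves are the strata of fixed representation type.
\end{lemma}

{\bf Proof of Theorem \ref{false}\,(ii)}:
The Cartan matrix of $Q$ is of indefinite type. By \cite[Theorem 4.3]{Kac} there is a vector $\beta$ with positive integer entries such that $(\beta,\epsilon_i)<0$ for all $i$. After doubling $\beta$, we may assume that all its entries are even. Then $g:=p(\beta)\geq2$. By Lemma \ref{CB}, the simple modules of dimension $\beta$ over the preprojective algebra of $Q$ form a variety of dimension $2g$.

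Put $v=2\beta$, $w_i=2$ for all $i$, and $r=\sum_iw_i\beta_i$. Add to $Q$ a vertex $\infty$, joined to each vertex $i$ by $w_i$ arrows. Lemma \ref{CB} applies to the dimension vector $(1,v)$ of the new quiver, and the affine quotient is $X=\mathfrak M_0(v,w)$. Let $\tX=\mathfrak M(v,w)$ be the smooth symplectic variety \cite{Nak} of representations that are generated at $\infty$. It is irreducible, and $\pi:\tX\to X$ is projective and is an isomorphism over the simple locus. So $\pi$ is a conical symplectic resolution, and
$$\dim X=4r-4(\beta,\beta)=4r+8g-8 .$$

Let $L_\infty$ be the one dimensional module at $\infty$. Consider the leaf $S$ of modules $L_\infty\oplus L\oplus L$, where $L$ is simple of dimension $(0,\beta)$. It has dimension $2g$, so
\begin{equation}\label{halfcodim}
\tfrac12\codim S=2r+3g-4 .
\end{equation}

A point of the fiber of $\pi$ over $L_\infty\oplus L\oplus L$ is a module generated at $\infty$ with these three composition factors. A maximal submodule of it vanishes at $\infty$, so the corresponding simple quotient is $L_\infty$. Hence all arrows ending at $\infty$ act by zero. The point is therefore given by a self-extension $R$ of $L$ over the preprojective algebra of $Q$, together with the maps starting at $\infty$. These maps range over an open subset of a vector space of dimension $\sum_iw_iv_i=2r$, on which $\operatorname{Aut}(R)$ acts freely.

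The points with $R\cong L\oplus L$ form a set of dimension at most $2r-4$. By \cite[Lemma 1]{CB0} we have $\dim\Ext^1(L,L)=2-(\beta,\beta)=2g$. So the non-split $R$ are parametrized by $\PP^{2g-1}$, and each has a two dimensional automorphism group. They contribute a set of dimension at most $(2g-1)+(2r-2)$. Thus the fiber has dimension at most $2r+2g-3$. As $g\geq2$, this is less than \eqref{halfcodim}. So $S$ is not relevant, and Corollary \ref{relevant} finishes the proof.
\qed

\section{A spanning set of the twisted cocenter}

In this section $\pi:\tX\to X$ is an arbitrary conical symplectic resolution.

\subsection{Base change from a smooth deformation}
We use the family of Lemma \ref{resfacts}\,(iv). Lift $x_1,\dots,x_n$ to homogeneous elements of $\OO(\cX)$. By the graded Nakayama lemma, these lifts and $t$ generate $\OO(\cX)$. So $\cX$ is a closed $\C^\times$-stable subvariety of $V\times\C$. Put $\cN:=\Pi_+\Omega_{\widetilde{\cX}}$, a complex of $D$-modules on $V\times\C$.

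\begin{lemma}\label{basechange}
The complex $\cN$ is a module in degree $0$. The element $t$ acts injectively on it, and $\cN/\cN t\cong P$.
\end{lemma}

\begin{proof}
For $j\geq1$, the locus where the fibers of $\Pi$ have dimension at least $j$ lies in $X$. It has codimension at least $2j$ in $X$, and so at least $2j+1$ in $\cX$. Thus $\Pi$ is small, and $\cN$ is concentrated in degree $0$. By base change \cite[Theorem 1.7.3]{HTT}, the complex $\cN\xrightarrow{\,t\,}\cN$, in degrees $-1$ and $0$, is quasi-isomorphic to $P$. The latter is concentrated in degree $0$.
\end{proof}

{\bf Proof of Theorem \ref{bound}\,(i)}:
Let $\cX^\circ=\{t\neq0\}$, a smooth closed subvariety of $V\times\C^\times$. By Lemma \ref{basechange} we have $\cN\subset\cN[t^{-1}]$, and $\cN[t^{-1}]$ is the direct image of $\Omega_{\cX^\circ}$ under this closed embedding. As a $D$-module on $V\times\C^\times$, it is generated by the volume form $\omega^d\wedge dt$. Choose $m$ so large that $u:=(\omega^d\wedge dt)\,t^m$ lies in $\cN$, and put
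$$\mathcal L:=u\,D[t]\subset\cN .$$
Here $D$ is, as before, the algebra of differential operators on $V$ alone.

\smallskip
{\it Step 1.} We show that $M(X)$ surjects onto $\mathcal L/\mathcal Lt$. A vector field tangent to $\cX^\circ$ acts on $u$ by minus the Lie derivative. The Hamiltonian vector field of a function on $\cX$ is tangent to the fibers of $t$ and preserves $\omega^d\wedge dt$. It extends to a vector field on $V$ with coefficients in $\C[V][t]$, and this element of $D[t]$ kills $u$. The ideal of $\cX$ also kills $u$. Modulo $t$, these elements give all the relations in \eqref{defM}. So $1\mapsto u$ defines the required surjection.

\smallskip
{\it Step 2.} We introduce an operator which preserves $\mathcal L$. For $y\in\cN[t^{-1}]$ put $\theta(y)=y\,\partial_t\,t$. The map $\theta$ is $D$-linear and satisfies
\begin{equation}\label{theta}
\theta(\cN)\subset\cN t,\qquad\theta(yt^j)=\bigl(\theta(y)-jy\bigr)t^j\quad(j\in\mathbb Z).
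\end{equation}
Hence $\theta$ acts on $\cN t^j/\cN t^{j+1}$ by the scalar $-j$.

The vector field of the conical action on $V\times\C$ has the form $\eta+\ell t\partial_t$ with $\eta\in D$. It is tangent to $\cX^\circ$, and it acts on the homogeneous form $u$ by a scalar. Therefore $\theta(u)\in uD$, and \eqref{theta} gives $\theta(\mathcal L)\subset\mathcal L$. It follows that $\mathcal L[t^{-1}]$ is stable under $\partial_t$. It also contains $\omega^d\wedge dt$, so
\begin{equation}\label{lattice}
\mathcal L[t^{-1}]=\cN[t^{-1}].
\end{equation}

{\it Step 3.} We show that $\mathcal L/\mathcal Lt$ surjects onto $P$. For $j\geq0$ put $\mathcal L^j=\mathcal L\cap\cN t^j$. Let $P_j$ be the image in $P=\cN/\cN t$ of $\{y\in\cN\mid yt^j\in\mathcal L\}$, and put $P_{-1}=0$. The $P_j$ form an increasing chain of $D$-submodules, whose union is $P$ by \eqref{lattice}. Since $P$ has finite length, $P_J=P$ for some $J$.

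Division by $t^j$ identifies $\mathcal L^j/\mathcal L^{j+1}$ with $P_j$. For $j\geq1$ we have $\mathcal Lt\cap\mathcal L^j=\mathcal L^{j-1}t$, because $t$ is injective on $\cN$; and $\mathcal Lt\subset\mathcal L^1$. Consequently
$$(\mathcal L^j+\mathcal Lt)/(\mathcal L^{j+1}+\mathcal Lt)\cong P_j/P_{j-1}\qquad(j\geq0).$$
So $\overline{\mathcal L}:=\mathcal L/(\mathcal L^{J+1}+\mathcal Lt)$ has a finite filtration with quotients $P_j/P_{j-1}$ for $0\leq j\leq J$. The $D$-linear map $\theta$ preserves this filtration, and acts by $-j$ on the $j$-th quotient. These scalars are distinct, so the eigenspaces of $\theta$ split the filtration. As $P$ is semisimple, we conclude that
$$\overline{\mathcal L}\cong\bigoplus_{j=0}^JP_j/P_{j-1}\cong P .$$
Together with Step 1, this gives $\sigma$.
\qed

\subsection{Reduction to the fixed scheme}
Let $\gamma$ be as in Theorem \ref{bound}\,(ii), and put $N=|\tX^\gamma|$. Let $\zeta$ be the vector field of $\gamma$. The $1$-form $\iota_\zeta\omega$ is closed and has weight $\ell>0$. By Cartan's formula for the conical action, it equals $d\phi$ for some $\phi\in A_\ell$. Thus $\{f,\phi\}=\pm\zeta(f)$, with a sign independent of $f$. We choose the generators $x_i$ so that $\phi$ is a linear function on $V$.

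\begin{lemma}\label{span}
Let $\mathcal B\subset A$ be a set of homogeneous elements whose images form a basis of $\OO(X^\gamma)$. Then $\mathcal B$ spans $\HP_0^\phi(X)$.
\end{lemma}

\begin{proof}
The ideal of $X^\gamma$ is generated by the vectors of nonzero weight for $\gamma$. So it is spanned by the products $g\{f,\phi\}$ with $f$ and $g$ homogeneous. Such a product has degree $\deg f+\deg g$, and in $\HP_0^\phi(X)$ it equals $-\{f,g\}$, which has degree $\deg f+\deg g-\ell$. Hence every element of $A_j$ is congruent to a linear combination of $\mathcal B$ plus an element of $A_{j-\ell}$. The lemma follows by induction on $j$.
\end{proof}

Next we compute the corresponding space on the resolution.

\begin{lemma}\label{count}
We have $\dim\Phi_\phi(P)=N$ and $\Tor_1^D(P,\C[V]e^\phi)=0$.
\end{lemma}

\begin{proof}
By the definition of the direct image,
$$\Tor_i^D(P,\C[V]e^\phi)=\mathbb H^{2d-i}\bigl(\tX,(\Omega^\bullet_{\tX},\,d+d\phi\wedge)\bigr).$$
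By Sumihiro's theorem, $\tX$ has a finite cover by affine open sets that are stable under the conical action. Let $C$ be the \v Cech complex of this cover which computes the right hand side. Say that a cochain of $q$-forms of weight $j$ has \emph{level} $j-q\ell$. The \v Cech differential and $d\phi\wedge$ preserve the level, while $d$ lowers it by $\ell$. So the cochains of level at most $s$ span a subcomplex $C_s$, and $C=\bigcup_sC_s$.

Each $H^i(\tX,\Omega^q_{\tX})$ is a finitely generated graded $A$-module, so its weights are bounded below. Filtering $C_s$ by $q$, we see that $C_s$ is acyclic for $s\ll0$.

The complex $\bigoplus_sC_s/C_{s-1}$ computes the hypercohomology of the Koszul complex $(\Omega^\bullet_{\tX},d\phi\wedge)$. The zero scheme of $d\phi$ is the fixed scheme $\tX^\gamma$, which is smooth and so consists of $N$ reduced points. Hence this hypercohomology is concentrated in degree $2d$ and has dimension $N$. By the long exact sequences of the pairs $C_{s-1}\subset C_s$, the same is true of the cohomology of $C$.
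\end{proof}

{\bf Proof of Theorem \ref{bound}\,(ii) and (iii)}:
Write $P=P'\oplus\delta^{\oplus a}$ as in \eqref{split}, and let $b=\dim\HP_0(X)$. Apply $\Phi_0$ to the surjection $M(X)\to P\to\delta^{\oplus a}$. By \eqref{PhiM}, we get $b\geq a$.

By part (i) and Lemma \ref{quotients}\,(ii), $M(X)$ surjects onto $P'$ and onto $\delta^{\oplus b}$. These two modules have no composition factor in common, so $M(X)$ surjects onto $P'\oplus\delta^{\oplus b}$. Now apply $\Phi_\phi$. Lemma \ref{span}, \eqref{PhiM} and Lemma \ref{count} give
$$\dim\OO(X^\gamma)\geq\dim\HP_0^\phi(X)\geq\dim\Phi_\phi(P')+b=N-a+b .$$
This proves (ii).

In the situation of (iii), the kernel of $\sigma$ is holonomic and supported at the origin. By Kashiwara's equivalence it is $\delta^{\oplus c}$ for some $c$. By Lemma \ref{count}, the sequence
$$0\to\C^c\to\HP_0^\phi(X)\to\Phi_\phi(P)\to0$$
is exact. Hence $c+N\leq\dim\OO(X^\gamma)=N$, and $c=0$.
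\qed

\section{On the slices in the affine Grassmannian}\label{slices}

Let $G$ be a simple adjoint group of type $A$, $D$ or $E$, with maximal torus $T$ and Weyl group $W$. Let $\Gr=G((z))/G[[z]]$. A coweight $\mu$ defines a point $z^\mu\in\Gr$, and we put $\Gr^\mu=G[[z]]z^\mu$. For $\nu\leq\lambda$, the number of simple coroots in $\lambda-\nu$ is denoted by $\hgt(\lambda-\nu)$. Let $G_1[z^{-1}]$ be the kernel of the map $G[z^{-1}]\to G$ that evaluates at $z=\infty$. For dominant $\mu\leq\lambda$, the slice is
$$\Wb^\lambda_\mu:=\overline{\Gr^\lambda}\cap G_1[z^{-1}]z^\mu .$$

From now on $\lambda=\lambda_1+\cdots+\lambda_k$ with each $\lambda_i$ minuscule, and $X_\mu=\Wb^\lambda_\mu$. Let
$$\operatorname{conv}:\Gr^{\lambda_1}\widetilde\times\cdots\widetilde\times\Gr^{\lambda_k}\longrightarrow\overline{\Gr^\lambda}$$
be the convolution map. Put $\tX_\mu=\operatorname{conv}^{-1}(X_\mu)$ and $F_\mu=\operatorname{conv}^{-1}(z^\mu)$. We need three known results.

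\begin{lemma}[{\cite[\S2]{KWWY}}]\label{KWWY}
The map $\tX_\mu\to X_\mu$ is a conical symplectic resolution for loop rotation, of dimension $2\hgt(\lambda-\mu)$ and with cone point $z^\mu$. The torus $T$ preserves the symplectic form. The symplectic leaves of $X_\mu$ are the sets $S_\nu=X_\mu\cap\Gr^\nu$ for dominant $\nu$ with $\mu\leq\nu\leq\lambda$.
\end{lemma}

\begin{lemma}[{\cite[\S1.2 and \S2.1]{Zhu}}]\label{Zhu}
Let $\OO(1)$ be the line bundle of level one on $\overline{\Gr^\lambda}$. The restriction of its global sections to the finite scheme $(\overline{\Gr^\lambda})^T$ is surjective, and
$$\dim H^0\bigl(\overline{\Gr^\lambda},\OO(1)\bigr)=\prod_{i=1}^k\dim H^0\bigl(\Gr^{\lambda_i},\OO(1)\bigr)=\prod_{i=1}^k|W\lambda_i| .$$
\end{lemma}

The Poisson varieties $\Wb^\lambda_\mu$ are also defined for coweights $\mu\leq\lambda$ that are not dominant \cite{BFN}.

\begin{lemma}[\cite{KPW}]\label{KPW}
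Let $\alpha$ be a simple coroot with $\mu+\alpha\leq\lambda$. The multiplication map of \cite{BFN} is a Poisson open immersion
$$T^*\C^\times\times\Wb^\lambda_{\mu+\alpha}\hookrightarrow\Wb^\lambda_\mu .$$
This holds for every dominant $\lambda$, compatibly with the inclusions $\Wb^\nu_\bullet\subset\Wb^\lambda_\bullet$ for dominant $\nu\leq\lambda$.
\end{lemma}

{\bf Proof of Theorem \ref{true}}:
For each dominant $\mu\leq\lambda$, choose a cocharacter $\gamma$ of $T$ so general that $X_\mu^\gamma=X_\mu^T$ as schemes and $\tX_\mu^\gamma=\tX_\mu^T$.

\smallskip
{\it Step 1.} We show that $\dim\OO(X_\mu^\gamma)=|\tX_\mu^\gamma|$. The $T$-fixed points of the convolution variety correspond to the tuples $(\nu_1,\dots,\nu_k)$ with $\nu_i\in W\lambda_i$, and such a point lies over $z^{\nu_1+\cdots+\nu_k}$. For any coweight $\mu$, let $n_\mu$ be the number of tuples with sum $\mu$, and let $l_\mu$ be the length of $(\overline{\Gr^\lambda})^T$ at $z^\mu$. Both numbers are invariant under $W$, and both vanish unless $\mu$ is conjugate to a dominant coweight which is at most $\lambda$.

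Let $\mu\leq\lambda$ be dominant. The only $T$-fixed point of $X_\mu$ is $z^\mu$. So $|\tX_\mu^\gamma|=n_\mu$, and $X_\mu^\gamma$ is a subscheme of $(\overline{\Gr^\lambda})^T$ supported at $z^\mu$. By \eqref{ineq},
\begin{equation}\label{squeeze}
n_\mu\leq\dim\OO(X_\mu^\gamma)\leq l_\mu .
\end{equation}
Thus $n_\mu\leq l_\mu$ for all coweights $\mu$. On the other hand, Lemma \ref{Zhu} gives
$$\sum_\mu l_\mu\leq\prod_i|W\lambda_i|=\sum_\mu n_\mu .$$
So equality holds in \eqref{squeeze}.

\smallskip
{\it Step 2.} By Step 1 and \eqref{ineq}, Conjecture \ref{conj}\,(a) holds for $X_\mu$. By Lemma \ref{resfacts}\,(iii), $\HP_0(X_\mu)$ has the dimension of $H^{2\hgt(\lambda-\mu)}(F_\mu,\C)$. By the geometric Satake correspondence \cite{MV}, this is the multiplicity of $V(\mu)$ in $V(\lambda_1)\otimes\cdots\otimes V(\lambda_k)$.

\smallskip
{\it Step 3.} We prove (c) by induction on $\hgt(\lambda-\mu)$. Let $P_\mu$ be the module $P$ for $X_\mu$, and let $\sigma:M(X_\mu)\to P_\mu$ be the surjection of Theorem \ref{bound}\,(i).

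Let $\nu$ be dominant with $\mu<\nu\leq\lambda$, and put $j=\hgt(\nu-\mu)$. Applying Lemma \ref{KPW} $j$ times, we get a Poisson open immersion $(T^*\C^\times)^j\times X_\nu\hookrightarrow X_\mu$. It maps $(T^*\C^\times)^j\times\{z^\nu\}$ onto an open subset of $\Wb^\nu_\mu=\overline{S_\nu}$. By Lemma \ref{ESfacts}\,(i), the induction hypothesis and Lemma \ref{resfacts}\,(ii),
$$m_{\overline{S_\nu}}(M(X_\mu))=m_{\{z^\nu\}}(M(X_\nu))=m_{\{z^\nu\}}(P_\nu)=\dim H^{2\hgt(\lambda-\nu)}(F_\nu,\C).$$
The leaf $S_\nu$ has codimension $2\hgt(\lambda-\nu)$ in $X_\mu$. Since $\operatorname{conv}$ is $G[[z]]$-equivariant, every fiber over $S_\nu$ is isomorphic to $F_\nu$. So the last number is also $m_{\overline{S_\nu}}(P_\mu)$, and hence $m_{\overline{S_\nu}}(\ker\sigma)=0$.

This holds for every leaf other than the cone point. By Lemma \ref{ESfacts}\,(ii), $\ker\sigma$ is supported at the cone point. Step 1 and Theorem \ref{bound}\,(iii) now show that $\sigma$ is an isomorphism. This proves (c), and (b) follows.
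\qed

\begin{corollary}
Let $\mathcal A$ be any filtered quantization of $\OO(\Wb^\lambda_\mu)$, with $\lambda$ and $\mu$ as in Theorem \ref{true}. Then the dimension of $\mathcal A/[\mathcal A,\mathcal A]$, and the number of finite dimensional simple $\mathcal A$-modules, are at most $[V(\lambda_1)\otimes\cdots\otimes V(\lambda_k):V(\mu)]$.
\end{corollary}

\begin{proof}
The space $\HP_0(\Wb^\lambda_\mu)$ surjects onto $\operatorname{gr}(\mathcal A/[\mathcal A,\mathcal A])$, and the characters of distinct finite dimensional simple modules are linearly independent.
\end{proof}

\begin{remark}
Hikita's conjecture identifies $\OO(X^\gamma)$ with the cohomology of the symplectic dual resolution. For slices it is studied in \cite{KTWWY}, and a proof for the Coulomb branches of all quivers is given in the preprint \cite{OA}. By Theorem \ref{bound}\,(ii), every instance of it gives an instance of Conjecture \ref{conj}\,(a), provided that the total Betti number of the dual resolution is $|\tX^\gamma|$. For nilpotent orbit closures outside type $A$, Hikita's conjecture can fail \cite{HKM}.
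\end{remark}

We have not decided Conjecture \ref{conj} for the Nakajima varieties of Dynkin or extended Dynkin quivers in general, nor for slices that are not simply laced. Each counterexample in Section 3 has a leaf that is not relevant, and we do not know whether this is the only obstruction.

\begin{question}
Let $\pi:\tX\to X$ be a conical symplectic resolution for which every symplectic leaf is relevant. Is the surjection $\sigma$ of Theorem \ref{bound} an isomorphism?
\end{question}

\end{document}
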